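# Lipschitz-free spaces and spaces of smooth functions determine the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lipschitz-free space $\mathcal F(\mathbb R^n)$ does not embed into $\mathcal F(\mathbb R^m)$ when $m<n$, either linearly or bi-Lipschitzly. In particular, $\mathcal F(\mathbb R^2)$ and $\mathcal F(\mathbb R^3)$ are not isomorphic. The same method shows that the spaces $C^k([0,1]^n)$, $k\ge1$, $n\ge2$, are pairwise non-isomorphic. It also shows that a complete metric space whose free space contains $\mathcal F(\mathbb R^n)$ has positive $n$-dimensional Hausdorff measure.

## 1. Introduction

For a pointed metric space $M$, let $\mathrm{Lip}_0(M)$ be the space of real Lipschitz functions vanishing at the base point. Its canonical predual, the closed span of the evaluations $\delta(x)$, is the Lipschitz-free space $\mathcal F(M)$. We write $I=[0,1]$, $|E|$ for Lebesgue measure, and $\mathcal H^n$ for Hausdorff measure.

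Abbar, Coine and Petitjean [1] characterize the weighted composition operators whose pre-adjoint embeds one free space into another. Such an embedding comes from a map between the metric spaces. A basic problem is to find what geometry survives an *arbitrary* linear embedding, and the first test case is dimension.

### Previous results

- Naor and Schechtman [18], building on Kislyakov [16], proved that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R)=L_1$. For any two distinct dimensions $m,n\ge2$, it has remained open whether $\mathcal F(\mathbb R^m)$ and $\mathcal F(\mathbb R^n)$ are isomorphic; see [17, §1.2 and Problem 1].
- Mason [17] proved that $\mathcal F(\mathbb R^m)$ has the Dunford–Pettis property. This distinguishes it from $\mathcal F(X)$ when $X$ is a separable Banach space failing that property. The case of a general infinite-dimensional $X$ was left open.
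- Kania and Kąkol [14] proved that $\mathcal F(E)$ embeds into neither $L_1$ nor $\mathcal F(\mathbb R\times\mathbb Z^j)$ when $E\subset\mathbb R^n$ has positive measure and $n\ge2$. Their invariant does not separate dimensions $n\ge2$ from each other.
- Aliaga, Gartland, Petitjean and Procházka [3] proved that, for complete $M$, the space $\mathcal F(M)$ contains $L_1$ if and only if $M$ is not purely $1$-unrectifiable.
- For $k\ge1$ and $n\ge2$, Henkin [12] proved that $C^k(I^n)$ is not isomorphic to $C(I)$, and Kislyakov [16] proved that it is not a quotient of a $C(K)$-space. To my knowledge, no two of these spaces were known to be non-isomorphic.

### New results

Let $\mathcal P(E)$ be the set of Borel probability measures on a compact set $E$, with the Wasserstein-1 (earthmover) distance. It is isometric to a subset of $\mathcal F(E)$.

**Theorem A.** *Let $1\le m<n$, and let $E\subset\mathbb R^n$ be compact with $|E|>0$. Then $\mathcal F(E)$ is not isomorphic to a subspace of $\mathcal F(\mathbb R^m)$. Moreover, $\mathcal P(E)$ has no bi-Lipschitz embedding into $\mathcal F(\mathbb R^m)$.*

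Thus the spaces $\mathcal F(\mathbb R^n)$ are pairwise non-isomorphic, and no two are even Lipschitz equivalent. For a Banach space $X$, the space $\mathcal F(X)$ embeds into $\mathcal F(\mathbb R^m)$ exactly when $\dim X\le m$. The earthmover metric over $\mathbb R^3$ has no bi-Lipschitz embedding into the one over $\mathbb R^2$.

**Theorem B.** *Let $k,l,m,n\ge1$. If $C^k(I^n)$ is isomorphic to a quotient of $C^l(I^m)$, then*
$$\binom{n+k-1}{k}\le\binom{m+l-1}{l},$$
*and in the case of equality $n\le m$. Consequently, for $m,n\ge2$, the spaces $C^k(I^n)$ and $C^l(I^m)$ are isomorphic if and only if $(k,n)=(l,m)$.*

**Theorem C.** *Let $M$ be a complete metric space. Suppose that $\mathcal F(M)$ contains an isomorphic copy of $\mathcal F(E)$, where $E\subset\mathbb R^n$ is compact and $|E|>0$. Then there are a compact set $K\subset M$ and a Lipschitz map $\pi:K\to\mathbb R^n$ with $|\pi(K)|>0$. In particular, $\mathcal H^n(M)>0$. If $M\subset\mathbb R^d$, then almost every linear map $\pi:\mathbb R^d\to\mathbb R^n$ has this property.*

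**Corollary D.** *Let $M\subset\mathbb R^d$ be closed and of $\sigma$-finite $\mathcal H^n$-measure. The following are equivalent.*

1. *$\mathcal F(M)$ contains an isomorphic copy of $\mathcal F(E)$ for some compact $E\subset\mathbb R^n$ with $|E|>0$.*
2. *$M$ is not purely $n$-unrectifiable.*
3. *$M$ contains a bi-Lipschitz copy of some such $E$.*

*In particular, for closed $M\subset\mathbb R^n$, the isomorphism class of $\mathcal F(M)$ determines whether $|M|>0$.*

Theorem A rules out weak\*-continuous operators from $\mathrm{Lip}_0(\mathbb R^m)$ onto $\mathrm{Lip}_0(\mathbb R^n)$. We do not decide whether, for $2\le m<n$, these duals can be isomorphic through an operator that is not weak\*-continuous.

### The idea

An operator $R:C^1(I^m)\to\mathrm{Lip}(I^n)$ can be written as
$$\nabla Rg(x)=\int b(x,y)\nabla g(y)\,dP_x(y),$$
where $b(x,y)$ is an $n\times m$ matrix. A gradient that oscillates rapidly in a direction $\xi$ has asymptotically no component perpendicular to $\xi$. Applying this to $R(\varphi g)$ for all smooth weights $\varphi$ makes the constraint hold at almost every point $(x,y)$ separately. So only points with $\xi\in\operatorname{ran}b(x,y)$ contribute to such oscillations. If $m<n$, these points form a null set for almost every $\xi$.

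The kernel representation is in the spirit of Kalton [13]. The use of multipliers modulo compact errors goes back to Bourgain [6], and resembles Tartar's localization principle [19]. Theorems B and C also use a theorem of De Philippis and Rindler [8].

## 2. Operators with values in gradients

All spaces are real. After scaling and translating, we assume that $E\subset I^n$ is compact and $|E|>0$.

Let $V=\mathrm{Sym}^k(\mathbb R^n)$ be the Euclidean space of symmetric $k$-tensors. It has dimension $\binom{n+k-1}{k}$, and $\nabla^kf$ takes values in it. For $\xi\in S^{n-1}$ put
$$\xi^k=\xi\otimes\dots\otimes\xi\in V,\qquad c_t(x)=\cos(t\,\xi\cdot x).$$
Note that $|\xi^k|=1$. We use the Riemann–Lebesgue lemma in the following form.

**(RL)** *Let $P$ be a finite measure on a product $I^n\times Z$ whose first marginal is absolutely continuous. Then $\int c_t(x)H\,dP\to0$ as $t\to\infty$, uniformly for $H$ in any relatively compact subset of $L_1(P)$.*

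Indeed, the first marginal of $HP$ is an $L_1$ function. Uniformity follows because the functionals involved have norm at most one. The same statement holds for $L_1(I^n)$.

Let $Y$ be a normed space. Call a linear map $U:Y\to L_\infty(E;V)$ *gradient-valued* if there is a constant $C$ such that, for every $g\in Y$, some $f\in W^{k,\infty}(I^n)$ satisfies
$$Ug=\nabla^kf\ \text{ a.e. on }E,\qquad \|f\|_{W^{k,\infty}}\le C\|g\|.$$

**Lemma 1.** *Let $U$ be gradient-valued, $\alpha\in L_1(E)$, and $w\in V$ with $w\cdot\xi^k=0$. Then*
$$\lim_{t\to\infty}\ \sup_{\|g\|\le1}\Big|\int_Ec_t\,\alpha\;w\cdot Ug\,dx\Big|=0.$$

*Proof.* Extend $\alpha$ by zero. It suffices to prove that $\int_{I^n}c_t\,\alpha\,w\cdot\nabla^kf\to0$ uniformly for $f$ in the unit ball of $W^{k,\infty}$. By approximation in $L_1(I^n)$, we may assume $\alpha\in C_c^\infty((0,1)^n)$.

Since $w\cdot\nabla^kc_t=0$, integration by parts gives $\int c_t\,w\cdot\nabla^k(\alpha f)=0$. The difference $\nabla^k(\alpha f)-\alpha\nabla^kf$ involves only derivatives of $f$ of order less than $k$. By Arzelà–Ascoli it ranges over a relatively compact set, so (RL) applies. ∎

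**Lemma 2.** *Let $Z$ be a compact Hausdorff space, $W$ a finite-dimensional Euclidean space, and $J:Y\to C(Z;W)$ a linear isometric embedding. Let $U:Y\to L_\infty(E;V)$ be bounded and linear. Then there are a finite positive Radon measure $P$ on $E\times Z$, whose first marginal is at most a multiple of Lebesgue measure, and a bounded Borel map $b:E\times Z\to\mathcal L(W,V)$, such that*
$$\int_E\alpha\,Ug\,dx=\int\alpha(x)\,b(x,z)Jg(z)\,dP(x,z)\qquad(\alpha\in L_1(E),\ g\in Y).\tag{1}$$

*Proof.* On $C(E\times Z;W)$ consider the seminorm
$$q(\Phi)=\|U\|\int_E\max_z|\Phi(x,z)|\,dx.$$
Given $g_1,\dots,g_r\in Y$, for almost every $x$ we have
$$\Big|\sum_j a_jUg_j(x)\Big|\le\|U\|\,\Big\|\sum_j a_jg_j\Big\|$$
for all rational $a_j$, and hence for all real $a_j$. Fix an orthonormal basis of $V$. For each coordinate $i$, the functional
$$\sum_j\alpha_j\otimes Jg_j\longmapsto\sum_j\int_E\alpha_j\,(Ug_j)_i\,dx\qquad(\alpha_j\in C(E))$$
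is therefore well defined and dominated by $q$.

By the Hahn–Banach and Riesz theorems, it is represented by a $W$-valued Radon measure $\nu_i$ with $|\int\Phi\cdot d\nu_i|\le q(\Phi)$ for all $\Phi$. Hence $\int\alpha(x)\,d|\nu_i|\le\|U\|\int_E\alpha\,dx$ for continuous $\alpha\ge0$. Put $P=\sum_i|\nu_i|$, and let $b$ have rows $d\nu_i/dP$. Then (1) holds for continuous $\alpha$, and by density for all $\alpha\in L_1(E)$. ∎

### Test elements of $\mathcal F(E)$

For a Lipschitz function $f$ on $E$, let $\nabla f\in L_\infty(E;\mathbb R^n)$ be the gradient of any Lipschitz extension of $f$. This is well defined because the gradient of a Lipschitz function vanishes almost everywhere on its zero set. For $h\in L_1(E;\mathbb R^n)$ put
$$\langle[h],f\rangle=\int_Eh\cdot\nabla f\,dx.$$

A weak\*-null sequence in $\mathrm{Lip}_0(E)$ has uniformly Lipschitz extensions tending uniformly to zero. Their gradients are weak\*-null in $L_\infty$. So $[h]$ is weak\*-sequentially continuous. As $\mathcal F(E)$ is separable, the Krein–Šmulian theorem gives $[h]\in\mathcal F(E)$. Clearly $\|[h]\|\le\|h\|_1$.

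Let $f_t\in\mathrm{Lip}_0(E)$ be $t^{-1}\sin(t\xi\cdot x)$ minus its value at the base point. Then
$$\operatorname{Lip}(f_t)\le1,\qquad\langle[c_t\xi],f_t\rangle=\int_Ec_t^2\,dx\longrightarrow|E|/2.\tag{2}$$

## 3. The rank argument and Theorem A

In this section and the next, $W=\mathrm{Sym}^l(\mathbb R^m)$ and
$$Y=\{g\in C^l(I^m):\partial^\beta g(0)=0\text{ for }|\beta|<l\},\qquad\|g\|=\|\nabla^lg\|_\infty.$$
On $Y$ this norm is equivalent to the $C^l$ norm.

Let $U:Y\to L_\infty(E;V)$ be gradient-valued. Apply Lemma 2 with $Z=I^m$ and $J=\nabla^l$ to obtain $P$ and $b$. For $F\in L_1(P;W)$ define $\Lambda_t(F)\in Y^*$ by
$$\Lambda_t(F)(g)=\int c_t(x)\,F(x,y)\cdot\nabla^lg(y)\,dP(x,y).$$
Since $\|\Lambda_t(F)\|\le\|F\|_1$, the set
$$\mathcal N_\xi=\{F\in L_1(P;W):\ \|\Lambda_t(F)\|\to0\text{ as }t\to\infty\}$$
is a closed subspace. By (1),
$$\Lambda_t(b^{\mathsf T}\xi^k)(g)=\int_Ec_t\;\xi^k\cdot Ug\,dx.\tag{3}$$

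**Lemma 3 (localization).** *If $w\in L_1(P;V)$ and $w\cdot\xi^k=0$ almost everywhere, then $b^{\mathsf T}w\in\mathcal N_\xi$.*

*Proof.* By Stone–Weierstrass and the closedness of $\mathcal N_\xi$, we may assume that $w=\alpha(x)\varphi(y)w_0$, where $\alpha,\varphi$ are polynomials and $w_0\perp\xi^k$ is constant.

Multiplication by $\varphi$ is bounded on $Y$. By Arzelà–Ascoli, the operator $K_\varphi g=\nabla^l(\varphi g)-\varphi\nabla^lg$ is compact from $Y$ to $C(I^m;W)$. Formula (1) gives
$$\Lambda_t(b^{\mathsf T}w)(g)=\int_Ec_t\,\alpha\;w_0\cdot U(\varphi g)\,dx-\int c_t\,\alpha\;w_0\cdot b\,K_\varphi g\,dP.$$
Both terms tend to zero uniformly for $\|g\|\le1$, the first by Lemma 1 and the second by (RL). ∎

**Proposition 4.** *Let $\Omega=\{(x,y):b(x,y)\text{ maps }W\text{ onto }V\}$. For almost every $\xi\in S^{n-1}$,*
$$1_{\Omega^c}\,b^{\mathsf T}\xi^k\in\mathcal N_\xi.$$
*In particular, if $\dim W<\dim V$, then for almost every $\xi$,*
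$$\lim_{t\to\infty}\ \sup_{\|g\|\le1}\Big|\int_Ec_t\;\xi^k\cdot Ug\,dx\Big|=0.\tag{4}$$

*Proof.* Let $(x,y)\notin\Omega$, and choose a nonzero $v\in V$ orthogonal to $\operatorname{ran}b(x,y)$. If $\xi^k\in\operatorname{ran}b(x,y)$, then $\xi$ is a zero of the nonzero homogeneous polynomial $v\cdot\xi^k$. Such $\xi$ form a null subset of the sphere. By Fubini's theorem, almost every $\xi$ satisfies
$$\xi^k\notin\operatorname{ran}b(x,y)\quad\text{for $P$-a.e. }(x,y)\in\Omega^c.$$

Fix such a $\xi$. Let $u(x,y)$ be the orthogonal projection of $\xi^k$ onto $(\operatorname{ran}b)^\perp=\ker b^{\mathsf T}$. The function $u$ is Borel, and nonzero almost everywhere on $\Omega^c$. On that set put
$$w=\xi^k-u/|u|^2.$$
Then $w\cdot\xi^k=0$ and $b^{\mathsf T}w=b^{\mathsf T}\xi^k$. By Lemma 3, $1_{\Omega^c\cap\{|w|\le N\}}b^{\mathsf T}\xi^k\in\mathcal N_\xi$ for every $N$. Letting $N\to\infty$ proves the first assertion.

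If $\dim W<\dim V$, then $\Omega$ is empty, and (3) gives (4). ∎

### Proof of Theorem A

Take $k=l=1$. By Kaufmann [15, Corollary 3.5], $\mathcal F(\mathbb R^m)$ is isomorphic to $\mathcal F(I^m)$. The latter embeds isometrically into $Y^*$, because every $1$-Lipschitz function on $I^m$ is a uniform limit of smooth $1$-Lipschitz functions. It therefore suffices to exclude embeddings into $Y^*$.

**Linear embeddings.** Let $T:\mathcal F(E)\to Y^*$ be bounded and linear. Define
$$Rg(x)=\langle T\delta(x),g\rangle,\qquad Ug=\nabla Rg.$$
Then $R:Y\to\mathrm{Lip}_0(E)$ is bounded, and $U$ is gradient-valued by McShane's extension theorem. Moreover, $\langle T[h],g\rangle=\int_Eh\cdot Ug\,dx$.

Since $m<n$, (4) gives $\|T[c_t\xi]\|\to0$ for almost every $\xi$. By (2), $\liminf_t\|[c_t\xi]\|\ge|E|/2$. So $T$ is not an isomorphic embedding.

**Bi-Lipschitz embeddings.** We use the weak\* differentiation method of Heinrich and Mankiewicz [11], through the following result [5, Theorem 3.5].

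> If $Y$ is separable and $\psi:\mathbb R^d\to Y^*$ is Lipschitz, then for almost every $s$ there is a linear map $T_s:\mathbb R^d\to Y^*$ with the following property. For every $v$, the quotients $(\psi(s+hv)-\psi(s))/h$ converge weak\* to $T_sv$ as $h\to0$, and their norms converge to $\|T_sv\|$.

This also applies to maps defined on a cube, by composing with a Lipschitz retraction.

Suppose that $\Phi:\mathcal P(E)\to Y^*$ satisfies
$$a\|\mu-\mu'\|\le\|\Phi(\mu)-\Phi(\mu')\|\le\|\mu-\mu'\|$$
for some $a>0$. Let $(x_i)_{i\ge1}$ be dense in $E$, and put $Ss=\sum_i2^{-i}s_i\delta(x_i)$ for bounded sequences $s$. For $s\in I^{\mathbb N}$, the element $Ss$ represents a probability measure, with the missing mass at the base point. Hence $\psi=\Phi\circ S$ is defined and continuous on $I^{\mathbb N}$.

Let $G$ be a countable dense subset of the unit ball of $Y$. Let $B_d$ be the set of $s\in(0,1)^{\mathbb N}$ at which the derivatives $\partial_v\langle\psi,g\rangle(s)$ exist for all $v\in\mathbb Q^d$ and $g\in G$, are additive in $v$, and satisfy
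$$a\|Sv\|\le\sup_{g\in G}|\partial_v\langle\psi,g\rangle(s)|\le\|Sv\|.$$
The set $B_d$ is Borel. By the quoted result and Fubini's theorem, it has full product measure.

Choose $s\in\bigcap_dB_d$. The vectors $Sv$, with $v$ rational and finitely supported, are dense in $\mathcal F(E)$. So the map sending $Sv$ to the weak\* derivative $\partial_v\psi(s)$ extends to a linear isomorphic embedding $\mathcal F(E)\to Y^*$. This was excluded above. ∎

## 4. Proof of Theorem B

Proposition 4 cannot separate $C^1(I^3)$ from $C^2(I^2)$, since both have three derivatives of top order. For such pairs we use ellipticity.

Call $A=(A_1,\dots,A_r)\in W^r$ *elliptic* if the polynomials $A_s\cdot\eta^l$ have no common zero $\eta\in\mathbb R^m\setminus\{0\}$. For a measure $\nu$ on $\mathbb R^m$, write $\nu^{\rm sing}$ for its singular part and $\nu^{\rm ac}$ for the density of its absolutely continuous part.

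We use the theorem of De Philippis and Rindler [8, Theorem 1.1].

> Let $\mathcal A$ be a linear constant-coefficient differential operator with principal symbol $\mathbb A$. If a vector-valued Radon measure $\mu$ satisfies $\mathcal A\mu=0$, then $\frac{d\mu}{d|\mu|}\in\bigcup_{|\eta|=1}\ker\mathbb A(\eta)$ at $|\mu|^{\rm sing}$-almost every point.

**Lemma 5.** *For each elliptic $A$ there is a constant $C(A)>0$ with the following property. Suppose that a finite signed measure $\nu$ and finite $W$-valued measures $\lambda_1,\dots,\lambda_r$ on $\mathbb R^m$ satisfy*
$$\int A_s\cdot\nabla^lg\,d\nu=\int\nabla^lg\cdot d\lambda_s\qquad(g\in C_c^\infty(\mathbb R^m),\ 1\le s\le r).$$
*Then*
$$\|\nu^{\rm sing}\|\le C(A)\sum_s\|\lambda_s^{\rm sing}\|,\qquad\sup_{\tau>0}\tau\,|\{|\nu^{\rm ac}|>\tau\}|\le C(A)\sum_s\|\lambda_s\|.$$

*Proof.* Apply the quoted theorem to $\mu=(\nu,\lambda_1,\dots,\lambda_r)$. At $|\mu|^{\rm sing}$-almost every point, the density $d\mu/d|\mu|=(a,v_1,\dots,v_r)$ satisfies
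$$(A_s\cdot\eta^l)\,a=v_s\cdot\eta^l\qquad(1\le s\le r)$$
for some unit vector $\eta$. Ellipticity and compactness of the sphere give $|a|\le C\sum_s|v_s|$. Integrating against $|\mu|^{\rm sing}$ proves the first estimate.

Taking Fourier transforms in the hypothesis gives, for $\eta\ne0$,
$$\hat\nu(\eta)=\sum_s\frac{A_s\cdot\eta^l}{\sum_j(A_j\cdot\eta^l)^2}\;\eta^l\cdot\hat\lambda_s(\eta).$$
These multipliers are smooth away from the origin and homogeneous of degree zero. They are therefore of weak type $(1,1)$, by the Mikhlin–Hörmander theorem. This proves the second estimate with a mollification $\nu*\rho_\delta$ in place of $\nu^{\rm ac}$. As $\delta\to0$, we have $\nu*\rho_\delta\to\nu^{\rm ac}$ almost everywhere, and Fatou's lemma finishes the proof. ∎

We return to the setting of Section 3.

**Lemma 6.** *Fix $\xi$. Suppose that, for $P$-almost every $(x,y)\in\Omega$,*
$$b(x,y)\eta^l\notin\mathbb R\xi^k\quad\text{for all }\eta\in S^{m-1}.\tag{5}$$
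*Then every $F\in L_1(P;W)$ that vanishes outside $\Omega$ belongs to $\mathcal N_\xi$.*

*Proof.* Let $w_1,\dots,w_r$ be a basis of $(\xi^k)^\perp$, and put $A_s=b^{\mathsf T}w_s$. By (5), the tuple $A(x,y)$ is elliptic almost everywhere on $\Omega$. By Lemma 3, $1_BA_s\in\mathcal N_\xi$ for every Borel set $B$.

For Borel $B\subset\Omega$, let $\nu_t^B$ be the second marginal of $c_t1_BP$, and put
$$\sigma(B)=\limsup_{t\to\infty}\|\nu_t^B\|.$$
It suffices to prove that $\sigma(B)=0$. Indeed, this gives $1_Bv\in\mathcal N_\xi$ for every constant $v\in W$, and simple functions are dense. Since $\|\nu_t^B\|\le P(B)$, the function $\sigma$ is countably subadditive on disjoint unions.

Fix $0<\varepsilon<1$. Up to a null set, we can partition $B$ into countably many Borel pieces $B'$ of positive measure with two properties.

(a) There is a constant elliptic tuple $A^0$ such that $\sum_s|A_s-A_s^0|<\varepsilon/C(A^0)$ on $B'$.

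(b) The second marginal $\mu$ of $1_{B'}P$ is either singular, or absolutely continuous with $a1_L\le\mu^{\rm ac}\le2a1_L$ for some $a>0$ and some Borel set $L$.

For (a), cover the set of elliptic tuples by countably many of the indicated open balls. For (b), subdivide each resulting piece according to $y$, using a Lebesgue-null set carrying the singular part of its marginal and the dyadic level sets of the density.

Fix a piece $B'$ and write $\nu_t=\nu_t^{B'}$. Let $g\in C_c^\infty(\mathbb R^m)$. Subtracting a Taylor polynomial puts $g|_{I^m}$ in $Y$ without changing $\nabla^lg$. Hence
$$\Big|\int A_s^0\cdot\nabla^lg\,d\nu_t\Big|\le\Big(\|\Lambda_t(1_{B'}A_s)\|+\int_{B'}|A_s-A_s^0|\,dP\Big)\|\nabla^lg\|_\infty.$$
By Hahn–Banach, for large $t$ the hypothesis of Lemma 5 holds for $A^0$ and $\nu_t$, with $\sum_s\|\lambda_s\|\le2\varepsilon P(B')/C(A^0)$. Therefore
$$\|\nu_t^{\rm sing}\|\le2\varepsilon P(B'),\qquad|\{|\nu_t^{\rm ac}|>\tau\}|\le2\varepsilon P(B')/\tau.$$

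Note that $|\nu_t|\le\mu$. If $\mu$ is singular, then $\|\nu_t\|\le2\varepsilon P(B')$. Otherwise $a|L|\le P(B')$, and taking $\tau=a\sqrt\varepsilon$ gives
$$\|\nu_t\|\le\tau|L|+2a\,|\{|\nu_t^{\rm ac}|>\tau\}|\le5\sqrt\varepsilon\,P(B').$$
Summing over the pieces yields $\sigma(B)\le5\sqrt\varepsilon\,P(B)$. Now let $\varepsilon\to0$. ∎

**Proof of Theorem B.** Let $R:C^l(I^m)\to C^k(I^n)$ be bounded, linear and onto. Take $E=I^n$ and $Ug=\nabla^kRg$ for $g\in Y$. We first show that
$$b^{\mathsf T}\xi^k\notin\mathcal N_\xi\quad\text{for every }\xi\in S^{n-1}.\tag{6}$$

For $t\ge1$, the functions $t^{-k}\cos(t\xi\cdot x-k\pi/2)$ are bounded in $C^k$ and have $k$-th gradient $c_t\xi^k$. By the open mapping theorem they equal $R(g_t+p_t)$, where the $g_t\in Y$ are bounded and the $p_t$ are bounded polynomials of degree less than $l$. The set $\{\nabla^kRp_t\}$ is relatively compact. So (3) and (RL) give
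$$\Lambda_t(b^{\mathsf T}\xi^k)(g_t)=\int_{I^n}c_t^2\,dx+o(1)\longrightarrow\tfrac12.$$
This proves (6). Proposition 4 now implies $\dim V\le\dim W$, which is the asserted inequality.

Suppose that $\dim V=\dim W$ and $m<n$. For $(x,y)\in\Omega$ the map $b=b(x,y)$ is invertible, and (5) fails exactly when
$$\xi^k\in\{\pm b\eta^l/|b\eta^l|:\eta\in S^{m-1}\}.$$
This set is a union of two smooth images of $S^{m-1}$, so it is $\mathcal H^{n-1}$-null. The map $\xi\mapsto\xi^k$ is an immersion of $S^{n-1}$, hence locally bi-Lipschitz. Thus, for each $(x,y)\in\Omega$, condition (5) holds for almost every $\xi$.

By Fubini's theorem, Lemma 6 applies for almost every $\xi$ and gives $1_\Omega b^{\mathsf T}\xi^k\in\mathcal N_\xi$. Together with Proposition 4, this contradicts (6). Hence $n\le m$.

If the two spaces are isomorphic, apply these conclusions in both directions. The binomial coefficients are equal, and then $m=n$. For $n\ge2$, the number $\binom{n+k-1}{k}$ is strictly increasing in $k$, so $k=l$. ∎

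## 5. Proof of Theorem C and Corollary D

In a general metric space there is no gradient to start from. We construct one from the embedding. It will be a derivation in the sense of Weaver [20].

Let $T:\mathcal F(E)\to\mathcal F(M)$ be an isomorphic embedding. For $g\in\mathrm{Lip}_0(M)$ put $Ug=\nabla T^*g$. This operator is gradient-valued, with $k=1$, and
$$\int_Eh\cdot Ug\,dx=\langle T[h],g\rangle.\tag{7}$$
Extend $U$ and the pairing to all Lipschitz functions by letting them vanish on constants.

Since $T^*$ is onto, there is $L\ge1$ such that every $1$-Lipschitz $f\in\mathrm{Lip}_0(E)$ equals $T^*g$ for some $g$ with $\operatorname{Lip}(g)\le L$.

We use the compact reduction theorem of Aliaga, Noûs, Petitjean and Procházka [4, Theorem 2.3].

> If $M$ is complete, $\mathcal W\subset\mathcal F(M)$ is relatively weakly compact and $\varepsilon>0$, then $\mathcal W\subset\mathcal F(K)+\varepsilon B_{\mathcal F(M)}$ for some compact $K\subset M$.

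The unit ball of $L_\infty(E;\mathbb R^n)$ is weakly compact in $L_1$. We can therefore fix a compact set $K\subset M$, containing the base point, such that
$$\operatorname{dist}(T[h],\mathcal F(K))\le\frac{|E|}{16L}\qquad\text{whenever }\|h\|_\infty\le1.\tag{8}$$

### Step 1. Construction of a derivation

Let $Z$ be the Stone–Čech compactification of $\{(p,q)\in M^2:p\ne q\}$. Let $Jg\in C(Z)$ be de Leeuw's transform of $g$, that is, the continuous extension of $(g(p)-g(q))/d(p,q)$. Lemma 2, with $W=\mathbb R$, gives a measure $P$ on $E\times Z$ and a bounded function $b$ with values in $\mathbb R^n$.

Let $Z_K\subset Z$ be the zero set of the continuous extension of
$$\min\{1,\operatorname{dist}(p,K)+d(p,q)\}.$$
By compactness of $K$, each $z\in Z_K$ is the limit of a net $(p_i,q_i)$ whose two coordinates converge to a common point $y(z)\in K$. For bounded Lipschitz $\varphi$, the extensions of $\varphi(p)$ and $\varphi(q)$ both take the value $\varphi(y(z))$ at $z$. This shows that $y(z)$ is unique and depends continuously on $z$.

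Let $Q$ be the image of $P|_{E\times Z_K}$ under $(x,z)\mapsto(x,y(z))$. It is a finite measure on $E\times K$. Let $Dg\in L_\infty(Q;\mathbb R^n)$ be the density, with respect to $Q$, of the image of $(b\,Jg)P|_{E\times Z_K}$.

Then $D$ is linear, $\|Dg\|_\infty\le C\operatorname{Lip}(g)$, and $Dg=0$ if $g$ is constant near $K$. The product rule for difference quotients gives
$$D(\varphi g)=\varphi(y)Dg+g(y)D\varphi\tag{9}$$
for bounded Lipschitz functions $\varphi$ and $g$.

### Step 2. Continuity of the derivation

Call a sequence $(g_j)$ *concentrating* if it is uniformly Lipschitz and there are $\varepsilon_j\to0$ such that $\|g_j\|_\infty\le\varepsilon_j$ and $g_j$ vanishes outside the $\varepsilon_j$-neighbourhood of $K$.

For such a sequence, $Jg_j\to0$ pointwise on $Z\setminus Z_K$. To see this, consider the pairs with $\operatorname{dist}(p,K)+d(p,q)>3\delta$, where $\delta>0$. If $d(p,q)\ge\delta$, then $|Jg_j(p,q)|\le2\varepsilon_j/\delta$. Otherwise both points are at distance more than $\delta$ from $K$, and $Jg_j(p,q)=0$ once $\varepsilon_j<\delta$. Every point of $Z\setminus Z_K$ lies in the closure of such a set of pairs.

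If $\varphi$ is bounded and Lipschitz, then $(\varphi g_j)$ is also concentrating. By (1), dominated convergence and (9),
$$\int_E\alpha\,U(\varphi g_j)\,dx=\int\alpha(x)\varphi(y)\,Dg_j\,dQ+o(1),\tag{10}$$
uniformly for $\|\alpha\|_\infty\le1$.

Now let $(g_j)$ be any uniformly Lipschitz sequence tending to zero uniformly on $K$. Choose $\varepsilon_j>\max_K|g_j|$ with $\varepsilon_j\to0$, and put
$$\theta_j=(\varepsilon_j-\operatorname{dist}(\cdot,K))^+,\qquad\tilde g_j=\max\{-\theta_j,\min\{g_j,\theta_j\}\}.\tag{11}$$
Then $(\tilde g_j)$ is concentrating, $\tilde g_j=g_j$ near $K$, and $\operatorname{Lip}(\tilde g_j)\le\max\{1,\operatorname{Lip}(g_j)\}$. In particular, $D\tilde g_j=Dg_j$.

For the sequence $(\tilde g_j)$ and fixed $\alpha,\varphi$, the left side of (10) tends to zero by (7). The products $\alpha(x)\varphi(y)$ span a dense subspace of $L_1(Q)$. We conclude that
$$\sup_j\operatorname{Lip}(g_j)<\infty\ \text{ and }\ \max_K|g_j|\to0\quad\Longrightarrow\quad Dg_j\to0\text{ weak* in }L_\infty(Q;\mathbb R^n).\tag{12}$$
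Applied to constant sequences, this shows that $Dg$ depends only on $g|_K$. So $D$ is also defined on $\mathrm{Lip}(K)$.

### Step 3. The derivation has rank $n$ on a set of positive measure

Choose a countable family $\mathcal G$ of Lipschitz functions maximizing $\int\dim\Sigma\,dQ$, where
$$\Sigma(x,y)=\operatorname{span}\{Dg(x,y):g\in\mathcal G\}.$$
The maximum is attained by the union of a maximizing sequence of families. By maximality, every Lipschitz $g$ satisfies $Dg\in\Sigma$ almost everywhere.

Suppose that $\Sigma\ne\mathbb R^n$ almost everywhere. By Fubini's theorem there is $\xi\in S^{n-1}$ with $\xi\notin\Sigma$ almost everywhere. We claim that
$$\langle T[c_{t_j}\xi],g_j\rangle\to0\quad\text{whenever $(g_j)$ is concentrating and }t_j\to\infty.\tag{13}$$

By (10) and Lemma 1,
$$\int c_{t_j}\,w\cdot Dg_j\,dQ\to0$$
when $w=\alpha(x)\varphi(y)w_0$ with $w_0\perp\xi$. By density, the same holds for all $w\in L_1(Q;\xi^\perp)$.

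Let $u$ be the orthogonal projection of $\xi$ onto $\Sigma^\perp$, and put $w=\xi-u/|u|^2$. Then $w\perp\xi$ and $w\cdot Dg_j=\xi\cdot Dg_j$ almost everywhere. Applying the preceding limit to $1_{\{|w|\le N\}}w$ gives
$$\limsup_j\Big|\int c_{t_j}\,\xi\cdot Dg_j\,dQ\Big|\le Q(|w|>N)\,\sup_j\|Dg_j\|_\infty.$$
Let $N\to\infty$. Then (7) and (10), with $\varphi=1$, prove (13).

Take the functions $f_j$ from (2), and choose $g_j$ with $T^*g_j=f_j$ and $\operatorname{Lip}(g_j)\le L$. Along a subsequence, $g_j$ converges uniformly on $K$ to the restriction of an $L$-Lipschitz function $g$ on $M$. Let $v_j$ be obtained from $g_j-g$ by the truncation (11). Writing $\gamma_j=T[c_j\xi]$, we have
$$\langle\gamma_j,g_j\rangle=\langle\gamma_j,g\rangle+\langle\gamma_j,v_j\rangle+\langle\gamma_j,g_j-g-v_j\rangle.$$
The left side tends to $|E|/2$ by (2). The first two terms on the right tend to zero, by (RL) and (13) respectively. The function $g_j-g-v_j$ is $4L$-Lipschitz and vanishes on $K$, so by (8) the last term is at most $|E|/4$. This is a contradiction.

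Hence $\Sigma=\mathbb R^n$ on a set of positive measure. Since $\mathcal G$ is countable, there is a Lipschitz map $\pi=(\pi_1,\dots,\pi_n):K\to\mathbb R^n$ such that
$$Q(\det D\pi\ne0)>0,\tag{14}$$
where $D\pi$ is the matrix with columns $D\pi_i$.

### Step 4. Every Lipschitz map $\pi$ satisfying (14) has $|\pi(K)|>0$

This step is a variant of known consequences of the De Philippis–Rindler theorem; compare [2, 8].

By (9), the chain rule
$$D(u\circ\pi)=D\pi\;\nabla u(\pi(y))$$
holds for polynomials $u$. It extends to $u\in C^1(\mathbb R^n)$ by $C^1$ approximation on a ball containing $\pi(K)$.

Choose $\delta>0$ so that $B=\{|\det D\pi|\ge\delta\}$ has positive measure. The matrix $(D\pi)^{-1}$ is bounded on $B$. Let $\nu$ be the image of $Q|_B$ under $(x,y)\mapsto\pi(y)$. For Lipschitz $u:\mathbb R^n\to\mathbb R$, define
$$\ell(u)=\int_B(D\pi)^{-1}D(u\circ\pi)\,dQ\in\mathbb R^n.$$
For smooth $u$, the chain rule gives $\ell(u)=\int\nabla u\,d\nu$.

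By (12), each coordinate of $\ell$ is weak\*-sequentially continuous on $\mathrm{Lip}_0(\mathbb R^n)$, and therefore belongs to $\mathcal F(\mathbb R^n)$. Every element of $\mathcal F(\mathbb R^n)$ has the form $u\mapsto\int h\cdot\nabla u\,dx$ with $h\in L_1(\mathbb R^n;\mathbb R^n)$; see [7, Theorem 1.1] or [10]. So there are integrable vector fields $h_s$ such that
$$\int\partial_su\,d\nu=\int h_s\cdot\nabla u\,dx\qquad(u\in C_c^\infty(\mathbb R^n),\ 1\le s\le n).$$

Apply the first estimate of Lemma 5 on $\mathbb R^n$, with $l=1$ and $A$ the standard basis. It gives $\nu^{\rm sing}=0$. Since $\nu$ is nonzero and concentrated on $\pi(K)$, we obtain $|\pi(K)|>0$.

### Step 5. Subsets of $\mathbb R^d$

Suppose that $M\subset\mathbb R^d$, with coordinate functions $y_1,\dots,y_d$. By the chain rule, every smooth $g$ satisfies
$$Dg\in\operatorname{span}\{Dy_1,\dots,Dy_d\}\quad\text{almost everywhere.}$$
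By mollification and (12), the same holds for every Lipschitz $g$. By Step 3, the vectors $Dy_i$ therefore span $\mathbb R^n$ on a set of positive measure.

At each point of that set, $\det D\pi$ is a nonzero polynomial in the entries of a linear map $\pi:\mathbb R^d\to\mathbb R^n$. By Fubini's theorem, almost every linear $\pi$ satisfies (14), and Step 4 applies. This completes the proof of Theorem C. ∎

### Proof of Corollary D

Assume (1). By Theorem C, almost every linear map $\mathbb R^d\to\mathbb R^n$ sends $M$ to a set of positive measure. In particular $d\ge n$, and (2) is immediate if $d=n$.

If $d>n$, it follows that the orthogonal projection of $M$ onto almost every $n$-plane has positive measure. By the Besicovitch–Federer theorem [9, §3.3], a purely $n$-unrectifiable Borel set of finite $\mathcal H^n$-measure projects to a null set on almost every $n$-plane. The same then holds for such sets of $\sigma$-finite measure. This proves (2).

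The implication (2)⇒(3) follows from the standard decomposition of a rectifiable set into bi-Lipschitz images of compact subsets of $\mathbb R^n$, up to a null set [9, 3.2.18]. Finally, (3)⇒(1) holds because a bi-Lipschitz embedding of metric spaces linearizes to an isomorphic embedding of their free spaces. ∎

## References

1. A. Abbar, C. Coine, C. Petitjean, *A pre-adjoint approach on weighted composition operators between spaces of Lipschitz functions*, arXiv:2304.12173.
2. G. Alberti, D. Bate, A. Marchese, *On the closability of differential operators*, J. Funct. Anal. (2025).
3. R. J. Aliaga, C. Gartland, C. Petitjean, A. Procházka, *Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions*, Trans. Amer. Math. Soc. 375 (2022).
4. R. J. Aliaga, C. Noûs, C. Petitjean, A. Procházka, *Compact reduction in Lipschitz-free spaces*, Studia Math. 260 (2021); arXiv:2004.14250.
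5. L. Ambrosio, B. Kirchheim, *Rectifiable sets in metric and Banach spaces*, Math. Ann. 318 (2000).
6. J. Bourgain, *The Dunford–Pettis property for the ball-algebras, the polydisc-algebras and the Sobolev spaces*, Studia Math. 77 (1984).
7. M. Cúth, O. Kalenda, P. Kaplický, *Isometric representation of Lipschitz-free spaces over convex domains in finite-dimensional spaces*, Mathematika 63 (2017).
8. G. De Philippis, F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016).
9. H. Federer, *Geometric Measure Theory*, Springer, 1969.
10. G. Godefroy, N. Lerner, *Some natural subspaces and quotient spaces of $L^1$*, Adv. Oper. Theory 3 (2018).
11. S. Heinrich, P. Mankiewicz, *Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces*, Studia Math. 73 (1982).
12. G. M. Henkin, *Impossibility of a uniform homeomorphism between spaces of smooth functions of one and of $n$ variables ($n\ge2$)*, Mat. Sb. 74 (1967).
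13. N. J. Kalton, *The endomorphisms of $L_p$ ($0\le p\le1$)*, Indiana Univ. Math. J. 27 (1978).
14. T. Kania, J. Kąkol, *Kwapień's property (K) in Lipschitz-free spaces*, arXiv:2610.36194.
15. P. L. Kaufmann, *Products of Lipschitz-free spaces and applications*, Studia Math. 226 (2015).
16. S. V. Kislyakov, *Sobolev imbedding operators and the nonisomorphism of certain Banach spaces*, Funct. Anal. Appl. 9 (1975).
17. F. Mason, *The Dunford–Pettis property for Lipschitz-free spaces over $\mathbb R^n$*, arXiv:2609.28842.
18. A. Naor, G. Schechtman, *Planar earthmover is not in $L_1$*, SIAM J. Comput. 37 (2007).
19. L. Tartar, *H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
20. N. Weaver, *Lipschitz Algebras*, 2nd ed., World Scientific, 2018.
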